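\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ev}{ev}

\title{Simultaneous Abel functions in one o-minimal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a single o-minimal expansion of $\RR_{\an,\exp}$ defines a solution of Abel's equation $A(f(x))=A(x)+1$ for every germ $f$ of positive level definable in $\RR_{\an,\exp}$. Its germs form a transexponential Hardy field, closed under composition and inversion, in which all these $f$ are conjugate. The solutions can also be made definable in parameters. In particular, tetration is o-minimal as a function of both base and height. The method also answers a question of Chernikov, Kaplan, and Padgett about Szekeres' Abel function.
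\end{abstract}

\maketitle

\section{Introduction}

Fix a real analytic function $L$ on $(0,\infty)$ with $L'>0$, $L(1)=0$, and
$$L(e^x)=L(x)+1,$$
for example Kneser's \cite{Kneser}. Its inverse $E$ outgrows every iterate of $\exp$. Boshernitzan \cite{Bosh} placed $E$ in a Hardy field. Padgett \cite[Theorem 1.2]{Padgett} proved that the germs of terms built from $\mathcal L_{\an}(\exp,\log)$, the functions $E^{(j)}$, and their inverses form a Hardy field closed under composition.

Chernikov, Kaplan, and Padgett \cite{CKP} recently strengthened this by proving that $(\RR_{\an,\exp},L)$ is o-minimal. Their theorem applies to one analytic Abel function of one map $e^x-c$, restricted to a half-line. They also show that analytic Abel functions for two different values of $c$ are never definable in the same o-minimal structure \cite[Corollary 8.4]{CKP}.

We show that once analyticity is relaxed to quasianalyticity, Abel's equation can be solved for all maps of exponential growth at once.

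\begin{defn}
Write $\exp_n$ and $\log_n$ for the $n$th iterates. Let $f$ be definable in $\RR_{\an,\exp}$ and tend to $+\infty$. Its \emph{level} is the integer $k$ such that $\log_{m+k}f(x)-\log_m x\to0$ for all large $m$ \cite{MM}. If $k\ge1$, put
$$A_f(x)=\lim_{n\to\infty}\Big(\frac1k L\big(f^{\circ n}(x)\big)-n\Big)$$
on any closed half-line where $f$ is continuous and $f(x)>x$.
\end{defn}

For example, $2^x$, $e^x-c$, $x^x$, $e^{\sqrt x}$, and $\exp(x^x)$ have positive level, and $A_{\exp}=L$.

\begin{theorem}\label{main}
These limits exist, and the expansion $\RR_{\mathrm{Abel}}$ of $\RR_{\an,\exp}$ by all the functions $A_f$ is o-minimal. Hence its germs at $+\infty$ form a Hardy field which contains Padgett's, is closed under composition and compositional inversion, and in which every $\RR_{\an,\exp}$-definable germ of positive level is conjugate to $x+1$.
\end{theorem}

Given $L$, there is no other choice of Abel functions, apart from additive constants (Remark \ref{abel}). The theorem also holds with parameters.

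\begin{theorem}\label{families}
Suppose we are given countably many $\RR_{\an,\exp}$-definable families $(f_w)$ of germs of positive level. Then some o-minimal expansion of $\RR_{\mathrm{Abel}}$ defines:
\begin{enumerate}
\item for each family, the function $(w,x)\mapsto A_{f_w}(x)$ on a set $\{x>\alpha(w)\}$, with $\alpha$ definable in $\RR_{\an,\exp}$;
\item for each $b_0>e^{1/e}$, a smooth function $T$ on $[b_0,\infty)\times[0,\infty)$ with
$$T(b,0)=1,\qquad T(b,y+1)=b^{T(b,y)},\qquad T(e,y)=E(y).$$
\end{enumerate}
\end{theorem}

Thus, for a polynomial $p$, the number of components of $\{b,c\ge2: p(b,c,T(b,m),T(c,n))=0\}$ is bounded independently of the heights $m,n$ of the two power towers.

Our last result answers the question left open in \cite[Example 1.6]{CKP}.

\begin{theorem}\label{szekeres}
Let $A_*$ be Szekeres' Abel function of $e^x-1$ \cite{Sz}. The expansion of $\RR_{\an,\exp}$ by $A_*$ on all of $(0,\infty)$ is o-minimal.
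\end{theorem}

We do not know whether Theorem \ref{main} extends to germs $f>x$ of level zero. Their Abel functions include the Fatou coordinates of parabolic germs, which our construction does not produce.

\subsection{Outline}

The proof counts orders of magnitude in a nonstandard extension of $\RR$. Section 2 shows that $r$ values of $E$ and $E'$ generate $r$ new magnitudes. Section 3 gives a normal form for germs of positive level. In Section 4, this normal form yields a function $H$ conjugating $f$ to an iterate of $\exp$. We show that $H$ is quasianalytic at finite points, and that $r$ nontrivial derivatives of $H$ at an infinite point again generate $r$ new magnitudes. Section 5 combines the two counts with Ramsey's theorem to bound numbers of critical points, and deduces o-minimality.

\subsection{Background on conjugacy and o-minimality}

Transferring an Abel function from one map to another by a limit goes back to L\'evy \cite{Levy} and Szekeres \cite{Sz}. \'Ecalle \cite{Ecalle} describes such conjugators by infinite compositions and discusses their quasianalytic, or cohesive, nature. Formal conjugacy is studied by Edgar \cite{Edgar} and Bagayoko \cite{Bag}.

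Counting exponentials against the rank of a value group is Wilkie's idea \cite{W96}, and our use of differential forms is modeled on Ax \cite{Ax}. Hermite interpolation is used in \cite{CKP} to recover iterated logarithms from an Abel function, and Lemma \ref{Ecount} is a variant of that step. Like \cite{CKP} and \cite{Fu}, we finish with a Morse argument in the manner of Milnor and with Wilkie's theorem of the complement. We do not use the main theorems of \cite{Padgett} or \cite{CKP}.

\subsection{Conventions and quoted results}

\emph{Smooth} means $C^\infty$, \emph{subanalytic} means definable in $\RR_{\an}$, and \emph{definable} alone refers to $\RR_{\an,\exp}$. All models contain $\RR$. We fix a sufficiently saturated elementary extension $\MM$ of $\RR$ equipped with all relations.

In any model, $\OO$ is the ring of finite elements, and $\preceq,\prec,\asymp,\sim$ refer to its valuation. The $\asymp$-class of an element is its \emph{magnitude}. We often identify an element with its class modulo $\OO$; a nonzero class has a well defined magnitude. For a subfield $F$ of a model of $T_{\an,\exp}$ put
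$$\Gamma(F)=\{\log|y|+\OO: y\in F^\times\}.$$
This is a copy of the value group of $F$.

A \emph{base structure} is a polynomially bounded o-minimal expansion $\mathcal R$ of $\RR_{\an}$ with field of exponents $\QQ$. We write $\langle X\rangle$ for definable closure in $\mathcal R$ and $\dim$ for the associated dimension. In Sections 3 and 4 these refer to $\mathcal R=\RR_{\an}$. A map $\partial$ \emph{respects} $g$ at $p$ if $\partial(g(p))=\nabla g(p)\cdot\partial p$. A \emph{derivation} on $\langle X\rangle$ is a map to a vector space that respects all $\mathcal R$-definable $C^1$ functions. Derivations are freely determined by their values on a basis for definable closure; see \cite{FK}.

We use analytic cell decomposition \cite{DM} and the following results.
\begin{enumerate}
\item[(F1)] \cite{DMM} $T_{\an}$ is model complete, and is axiomatized over real closed fields by identities between restricted analytic functions. In a model of $T_{\an,\exp}$, a subfield containing $\RR$ is an elementary substructure if it is closed under $\exp$, $\log$, and evaluation of convergent real power series at infinitesimals.
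\item[(F2)] \cite[\S5]{vdD} For models $F\subseteq F'$ of the theory of a base structure, $\dim_\QQ\Gamma(F')/\Gamma(F)\le\dim(F'/F)$.
\item[(F3)] Let $F\vDash T_{\an}$, and let $m>0$ have a magnitude not occurring in $F$. Every nonzero element of the model of $T_{\an}$ generated by $F$ and $m$ is $\mu_0\Phi(\mu_1,\dots,\mu_n)$. Here $\mu_i\in F^\times m^\QQ$, the elements $\mu_1,\dots,\mu_n$ are infinitesimal, and $\Phi$ is a convergent real power series with $\Phi(0)=1$. This is the preparation theorem \cite[Th\'eor\`eme 1]{LR} evaluated at $m$, since for a center $c\in F$ one of $c/m$, $m/c$ is infinitesimal.
\item[(F4)] \cite[\S5]{RSW} Consider a locally defined class of smooth functions which contains the analytic functions and is closed under composition, differentiation, implicit functions, and division by a coordinate. If its germs are determined by their Taylor series, then its restrictions to compact boxes generate a base structure.
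\item[(F5)] \cite[Theorem 1.9]{W99} An expansion of the real field by total smooth functions is o-minimal if, for each quantifier-free definable set, its intersections with affine subspaces have a bounded number of components.
\end{enumerate}

\section{Growth of \texorpdfstring{$E$}{E} and its derivatives}

In this section $E$ may be any smooth solution of $E(a+1)=\exp E(a)$ on a half-line with $E'>0$. As in \cite{Bosh,Padgett}, put $E_0=E$ and $E_{j+1}=E_j'/E_j$. The first lemma comes from those papers. We include a proof that does not use analyticity.

\begin{lemma}\label{growth}
For each $j\ge1$, as $a\to+\infty$:
\begin{enumerate}
\item $E(a)\le E'(a)$ and $|E^{(j)}(a)|\le E(a)E(a-1)^{3j}\le E(a)^2$, so $\log E'(a)\sim E(a-1)$;
\item $E_j(a)\sim E'(a-j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $E'(a+1)=E(a+1)E'(a)$ we get $E'\to\infty$, and then $E'\ge E$. Let $B=\max_{1\le i\le j}|E^{(i)}|$. Fa\`a di Bruno's formula gives $B(a+1)\le CE(a+1)B(a)^j$. So $v(a)=\log B(a)/E(a-1)$ satisfies $v(a+1)\le1+o(1)+o(1)v(a)$, and $\limsup v\le1$. Thus $B\le E^2$ eventually, and substituting this back proves (1).

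Write $E_j(a)=E'(a-j)(1+\epsilon_j(a))$, so that $\epsilon_1=0$. We claim that $\epsilon_j$ and each of its derivatives are $O(E(a-j)^{-1/2})$. With $b=a-j-1$ and $h=E''/E'$, logarithmic differentiation gives
$$\epsilon_{j+1}(a)=\frac{1}{E'(b)}\Big(h(b)+\frac{\epsilon_j'(a)}{1+\epsilon_j(a)}\Big).$$
The functions $h^{(i)}$ and $E'\cdot(1/E')^{(i)}$ are polynomials in the quotients $E^{(n)}/E'$. By (1), their values at $b$ are bounded by powers of $E(b-1)$. The claim follows by induction.
\end{proof}

For positive infinite $a,a'\in\MM$, write $a\approx a'$ if $E(a-j)\asymp E(a'-j')$ for some $j,j'\in\NN$. Taking logarithms, we may increase $j$ and $j'$ together, so this is an equivalence relation.

\begin{lemma}\label{close}
Let $a,a'$ be positive infinite.
\begin{enumerate}
\item If $|a-a'|\le1/E(a-m)$ for some $m\in\NN$, then $a\approx a'$.
\item If $a\approx a'$, then $a-a'$ is infinitely close to an integer. If that integer is $0$, then $E^{(i)}(\xi-m)-E^{(i)}(a-m)$ is infinitesimal for all large $m\in\NN$, all $i\in\NN$, and all $\xi$ between $a$ and $a'$.
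\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the bound $|(1/E)'|\le1$ gives $E(a-m-1)\sim E(a'-m-1)$. For (2), suppose $E(a-j)\asymp E(a'-j')$. Then $E(a-j-1)-E(a'-j'-1)$ is finite. Since $E'\ge E$, we get $(a-j)-(a'-j')\preceq1/E(a-j-1)$. If $j=j'$ and $m\ge j+2$, then $E^{(i+1)}(\xi-m)\preceq E(a-m)^2\prec E(a-j-1)$. Apply the mean value theorem.
\end{proof}

\begin{lemma}\label{Ecount}
Let $a^1,\dots,a^\nu$ be distinct, equivalent under $\approx$, and infinitely close to each other. Let $m\in\NN$ be large and put $b=a^1-m$. Any subfield of $\MM$ containing $\log E'(b)$ and all $a^i$, $E(a^i-m)$, $E'(a^i-m)$ contains elements asymptotic to $E'(b-1),\dots,E'(b-2\nu)$.
\end{lemma}

\begin{proof}
Form divided differences of $E$ at the nodes $a^i-m$, each taken twice. By their mean value property and Lemma \ref{close}, the field contains $E^{(j)}(b)$ up to an infinitesimal, for $0\le j<2\nu$.

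For $j\ge1$, the number $E^{(j)}(b-1)=(\log E)^{(j)}(b)$ is a polynomial in the quotients $E^{(i)}(b)/E(b)$, $i\le j$. These are bounded by powers of $E(b-1)$, and we know them with error $O(E(b)^{-1/2})$. So the field contains $E^{(j)}(b-1)$ up to an infinitesimal, for $1\le j<2\nu$. The case $j=1$ gives the first required element.

Dividing by $\log E'(b)=E(b-1)+O(E(b-2))$, we obtain $E^{(j)}(b-1)/E(b-1)$ with error $O(E(b-1)^{-1/2})$. Now
$$E^{(j)}/E=E_1\cdots E_j+p_j(E_1,\dots,E_{j-1})$$
for integer polynomials $p_j$, and $1\le E_j(b-1)\le E(b-2)^2$. Solving successively for the $E_j$ multiplies the errors only by powers of $E(b-2)$. We get elements asymptotic to $E_j(b-1)\sim E'(b-1-j)$, for $1\le j<2\nu$.
\end{proof}

\section{A normal form for germs of positive level}

We will write $f^{-1}$, up to conjugacy, as a product of logarithms and very small perturbations of the identity. To obtain uniformity in parameters, we work over an arbitrary $K\vDash T_{\an,\exp}$.

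\subsection{Germs without logarithms}

Let $\HH$ be the field of germs at $+\infty$ of functions definable in $K$. It is the elementary extension of $K$ generated by $x>K$. Put $x_n=\exp_n x$ and
$$F_{-1}=K,\qquad F_0=\langle K,x\rangle,\qquad F_{n+1}=\langle F_n,e^{F_n}\rangle\quad(n\ge0),\qquad F=\bigcup_nF_n.$$
Let $\mm_n$ consist of the elements whose absolute value is below every positive element of $F_n$. Say that $g$ has \emph{height} $n\ge0$ if $\exp_n(x^{1/C})\le|g|\le\exp_n(x^C)$ for some positive integer $C$. In that case
\begin{equation}\label{loglevel}
\log_{n+3}|g|-\log_3x\to0.
\end{equation}
The \emph{monomials} of $F_0$ are the elements of $K^\times x^\QQ$. For $n\ge1$, the monomials of $F_n$ are the elements $be^y$, where $b\in F_{n-1}^\times$ and $y\in F_{n-1}$ is zero or has height $n-1$.

\begin{lemma}\label{structure}
Let $n\ge0$.
\begin{enumerate}
\item Each nonzero $g\in F_n$ is $\mu_0\Phi(\mu_1,\dots,\mu_m)$ as in \textup{(F3)}, with the $\mu_i$ monomials of $F_n$.
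\item Each $g\in F_n$ has height $n$ or lies in $F_{n-1}+\mm_{n-1}$.
\item $F_n$ is closed under differentiation, and $F_n\circ\exp\subseteq F_{n+1}$. For each $g\in\HH$, some $g\circ\exp_j$ lies in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) and (2) together by induction. For $n=0$, (1) is (F3). For $n\ge1$, choose a $\QQ$-basis $(y_i)$ of a complement in $F_{n-1}$ of $F_{n-1}\cap(F_{n-2}+\mm_{n-2})$. Exponentials of the latter space already lie in $F_{n-1}$, so the $e^{y_i}$ generate $F_n$ over $F_{n-1}$. A nonzero combination $y$ of the $y_i$ has height $n-1$, so $e^{|y|}>F_{n-1}$. Hence each $e^{y_i}$, when adjoined, has a new magnitude, and repeated use of (F3) gives (1).

If a monomial is not in $F_{n-1}$, then it or its inverse has height $n$. This gives (2) when $\mu_0\notin F_{n-1}$. When $\mu_0\in F_{n-1}$, replace each $\mu_i\notin F_{n-1}$ by $0$. This changes $g$ by an element of $\mm_{n-1}$.

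The first two assertions of (3) follow by induction. By (1), $\log|g|\in F+\QQ\log x$ for $g\in F^\times$. So $\bigcup_jF\circ\log_j$ is closed under $\log$, and equals $\HH$ by (F1).
\end{proof}

In particular, every germ $f>K$ in $\HH$ has a level.

\subsection{Factoring into pure germs}

Write $g^{[j]}=\log_j\circ\, g\circ\exp_j$. Call $\psi=x+\epsilon$ \emph{pure of height} $n\ge1$ if $\epsilon\in F_n\cap\mm_{n-1}$. Then $\psi^{[1]}=x+\log(1+e^{-x}\epsilon(e^x))$ is pure of height $n+1$.

\begin{lemma}\label{normal}
Let $f\in\HH$ have level $k\ge1$. There are $g\in\HH$ of level $0$ and pure germs $\chi_0,\dots,\chi_{k-1}$ of a common height $d$ such that
\begin{equation}\label{nf}
g^{-1}\circ f^{-1}\circ g=\chi_0\circ\log\circ\,\chi_1\circ\log\circ\cdots\circ\chi_{k-1}\circ\log.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le n\le N$ put $G_{n,N}=x+(F_N\cap\mm_n)$. Let $\phi\in G_{0,N}$. By Lemma \ref{structure}(2), $F_N$ contains the exponential of each of its elements that is bounded by an element of $F_{N-1}$. Induction on $i$ therefore gives $F_i\circ\phi\subseteq F_N$ for $i\le N$. So each $G_{n,N}$ is closed under composition.

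Next let $\psi$ be pure of height $n$. It lies in a field $F'=\langle K,x,e^{\theta_1},\dots,e^{\theta_m}\rangle$ with $\theta_i\in F_{n-1}\cap\langle K,x,e^{\theta_1},\dots,e^{\theta_{i-1}}\rangle$. By the mean value theorem $\theta_i\circ\psi-\theta_i$ is infinitesimal, so inductively $F'\circ\psi\subseteq F'$. These two fields have the same finite dimension over $K$, so they are equal. Thus $\psi^{-1}\in F'$, and $\psi^{-1}$ is pure of height $n$.

If $\phi\in G_{n-1,N}$ and $n\le N$, then Lemma \ref{structure}(2) gives a pure $\psi$ of height $n$ with $\phi-\psi\in\mm_n$. By the above, $\phi=\psi\circ\tilde\phi$ with $\tilde\phi\in G_{n,N}$.

Now write $f^{-1}=\phi\circ\log_k$, where $\phi$ has level $0$. Conjugation by $g$ replaces $\phi$ by $g^{-1}\circ\phi\circ g^{[k]}$. Taking $g=\phi$, we may replace $\phi$ by $\phi^{[k]}$ as often as we like. For large $m$ we have $\phi^{[m]}=x+\epsilon$ with $\epsilon\to0$. For large $j$ we have $\epsilon(x_j)\in F$, and so
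$$\phi^{[m+j]}=\log_j(x_j+\epsilon(x_j))\in x+(F\cap\mm_0).$$
We may thus assume $\phi\in G_{0,N}$ with $N\ge1$.

Conjugation by the first pure factor replaces $\psi\circ\tilde\phi\in G_{n-1,N}$ by $\tilde\phi\circ\psi^{[k]}\in G_{n,\max(N,n+k)}$. After finitely many such steps $\phi\in G_{n,n+k}$. Then $\phi=\psi_{n+1}\circ\cdots\circ\psi_{n+k}$ with $\psi_i$ pure of height $i$. Set $\psi_{i+k}=\psi_i^{[k]}$ for $i>n$. Further steps turn $\phi$ into $\psi_d\circ\cdots\circ\psi_{d+k-1}$ with $d>n+k$. Finally $\psi_{d+j}=\chi_j^{[j]}$, where $\chi_j=\psi_{d+j-k}^{[k-j]}$ is pure of height $d$. This is \eqref{nf}.
\end{proof}

\begin{rmk}\label{raise}
Conjugating \eqref{nf} by $\chi_0$ replaces the factors by $\chi_1^{[1]},\dots,\chi_{k-1}^{[1]},\chi_0^{[1]}$. So $d$ can be raised at will, uniformly in any parameters.
\end{rmk}

\subsection{Building pure families}

A \emph{chain} on an open subset of $\RR^n$ is a finite list of functions beginning with the coordinates. Each later member is the exponential of an earlier one, the logarithm of a positive earlier one, or $\Phi$ applied to earlier ones, where $\Phi$ is subanalytic and analytic on an open set containing their range. The arguments of the exponential steps and the values of the logarithmic steps are the \emph{phases}. A function is \emph{explicit} if it belongs to a chain. Every partial derivative of a member is obtained by applying some such $\Phi$ to the members.

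\begin{defn}
Let $Q$ be a finite disjoint union of open subsets of spaces $\RR^p$, $p\ge0$, each the image of $\RR^p$ under an explicit diffeomorphism. Let $\beta:Q\to[1,\infty)$ be explicit and proper. A \emph{pure family} of height $d\ge2$ over $Q$ is a function $\chi(q,x)=\chi_q(x)$ on $\{x>\beta(q)\}$ such that, for some integer $C\ge2$:
\begin{enumerate}
\item[(P1)] Around each $(q,x)$, the function $\chi-x$ extends holomorphically to the polydisc of radius $\rho(x)=1/\exp_{d-2}(x^C)$, with modulus at most $\eta(x)=1/\exp_d(x^{1/C})$.
\item[(P2)] Over each component of $Q$, $\chi$ belongs to a chain having $x$ as a phase. Logarithms are applied only to functions of $q$, exponentials involving $x$ are nested to depth at most $d$, and each phase satisfies $|\partial_x\theta|\le\exp_{d-1}(x^C)$.
\item[(P3)] Distinct $q$ give distinct germs $\chi_q$ at $+\infty$. For each nonzero tangent vector $v$ at $q$, the germ $\partial_v\chi_q$ is nonzero.
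\end{enumerate}
\end{defn}

By (P2), the members of the chain lie in $F_d$ for every $K$ and $q\in Q(K)$. After a constant is added to $\beta$, the family $\chi^{[1]}$ is pure of height $d+1$ with the same $C$. Indeed, $\exp$ maps the disc of radius $1/\exp_{d-1}(x^C)$ about $x$ into the disc of radius $\rho(e^x)$ about $e^x$, and the new logarithm is only needed near $1$.

\begin{ex}\label{tetration}
Let $\phi_c=x+\log(1-ce^{-x})$ and
$$\chi_c=\phi_c^{[1]}=x+\log\big(1+e^{-x}\log(1-ce^{-e^x})\big).$$
This is a pure family of height $2$ over $\RR$, with $C=2$, phases $x$ and $e^x$, and $\beta(c)=c^2+\mathrm{const}$. The inverse of $f=e^x+c$ is $\phi_c\circ\log$, so \eqref{nf} holds with $g=\phi_c$ and the single factor $\chi_c$.
\end{ex}

\begin{prop}\label{extend}
Let $\chi$ be a pure family over $Q$, and let $(f_w)$ be a definable family of germs of positive level. For some $j$, the family $\chi^{[j]}$ extends to a pure family over a set $Q\sqcup Q'$ which supplies the factors in \eqref{nf} for every $f_w$. The levels are bounded, and $g$ and the parameters of the factors depend definably on $w$.
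\end{prop}

\begin{proof}
We first establish (P1) and (P2) generically. Let $K$ be generated by a tuple $q$ that is independent over $\RR$ in the sense of $T_{\an,\exp}$. View elements of $\HH$ as definable functions of $(q,x)$. A statement holds \emph{generically} if it holds on some definable set in the type of $(q,x)$.

Each element of $K$ is generically explicit, and extends to polydiscs whose radius and bound lie in $K^{>0}$. Indeed, the Schwarz lemma lets us make the variation of such an extension smaller than any given positive element of $K$. So the elements with this property are closed under the operations in (F1).

Call $y\in\HH$ \emph{$n$-stable} if, generically, it extends to the polydisc of radius $1/\exp_n(x^C)$ for some $C$, with modulus at most twice that at the center. By the Schwarz lemma, enlarging $C$ makes the relative variation smaller than any given $1/\exp_n(x^{C'})$. Hence $e^y$ is $n$-stable whenever $y\in F_n$ is. By Lemma \ref{structure}(1) and induction, elements of $F_0$ are $0$-stable and elements of $F_{n+1}$ are $n$-stable.

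Let $x+\epsilon$ be pure of height $d\ge2$, with $\epsilon\neq0$. Write $\epsilon=\mu_0\Phi(\mu_1,\dots,\mu_m)$ with $\mu_i=b_ie^{y_i}$. Here $y_i\le0$ and $y_0\ne0$. The $b_i,y_i$ are $(d-2)$-stable. So for large $C$, the extension of $\mu_i$ to the polydisc of radius $\rho$ is bounded by the infinitesimal $2|b_i|e^{y_i/2}$. This gives (P1) generically. Lemma \ref{structure} also gives (P2) generically.

Now apply Lemma \ref{normal} over the model generated by $w$, for each type of $w$. The levels, the identity \eqref{nf}, and the purity of the factors are witnessed by a formula in that type. By compactness finitely many formulas suffice. By Remark \ref{raise}, we may assume that all factors have the same height as some $\chi^{[j]}$. They form a definable family, pure in every model. Discard the germs occurring in $\chi^{[j]}$, and use definable choice to keep one parameter for each remaining germ. Let $Z$ be the resulting parameter set.

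We partition $Z$ by induction on its dimension, so we may ignore subsets of smaller dimension. Identify its top-dimensional cells with open cells. By the generic case and compactness, they split into finitely many open sets on which (P1) and (P2) hold above a definable threshold $\beta\ge1$. The second part of (P3) fails only on a set with empty interior. Otherwise the germ would be constant along the integral curves of a nonvanishing vector field.

Finally, split these open sets into open cells on which $\beta$ is explicit and whose boundary functions, at every stage, are explicit. This is possible by induction on the number of variables, because definable functions are generically explicit. Such a cell admits a diffeomorphism $\kappa$ from $\RR^p$ with $\kappa$ and $\kappa^{-1}$ explicit. Adding $|\kappa^{-1}|^2$ makes $\beta$ proper.
\end{proof}

\section{The conjugating function \texorpdfstring{$H$}{H}}

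Fix a pure family $\chi$ of height $d$ and an integer $k\ge1$. Let $P=Q^k$. For $t=(q_0,\dots,q_{k-1})\in P$, read indices modulo $k$ and put $st=(q_1,\dots,q_{k-1},q_0)$. Let
$$U=\{(t,x):x>\beta(t)\},\qquad \beta(t)=\beta_*+\beta(q_0)+\cdots+\beta(q_{k-1}),$$
where $\beta_*$ is a large constant. The symbol $\partial^\alpha$ denotes a partial derivative in $(t,x)$.

\subsection{Constructing \texorpdfstring{$H$}{H}}

Put $\psi_j=\chi_{q_j}^{[j]}$ and $H_{t,j}=\psi_0\circ\cdots\circ\psi_j$, with $H_{t,-1}=x$. Let $\rho_j=\rho(x_j)/x_j^2$ and $\eta_j=\eta(x_j)$.

\begin{lemma}\label{converge}
On $U$ we have
\begin{equation}\label{cauchy}
|\partial^\alpha(H_{t,j}-H_{t,j-1})|\le2\,\alpha!\,(4/\rho_j)^{|\alpha|}\eta_j.
\end{equation}
Hence $H(t,x)=H_t(x)=\lim_jH_{t,j}(x)$ is smooth, and all derivatives of $H-x$ tend to $0$ as $x\to\infty$, uniformly in $t$. Moreover $H_t'\ge1/2$, the functions $H_t$ and $H_{t,j}$ are within $3\eta(x)$ of $x$, and
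\begin{equation}\label{fe}
H_t(x)=\chi_{q_0}\big(\log H_{st}(e^x)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta_j$ be the polydisc of radius $\rho_j$ about $(t,x)$. Since $\prod_{i=1}^j2x_i\le x_j^2$, the map $\exp_j$ sends the disc of radius $\rho_j$ about $x$ into the disc of radius $\rho(x_j)$ about $x_j$. Also $\log_j$ is $1$-Lipschitz on the unit disc about $x_j$. So $\psi_j$ is holomorphic on $\Delta_j$ and differs from the identity by at most $\eta_j$.

For large $\beta_*$ we have $\rho_{j+1}\le\rho_j/2$ and $\eta_j\le4^{-j-2}\rho_j$. Thus $\psi_j$, acting on the last coordinate, maps $\frac14\Delta_j$ into $\frac12\Delta_j\subseteq\frac14\Delta_{j-1}$. On $\frac12\Delta_j$ we have $|\psi_j'-1|\le2\cdot4^{-j-2}$. It follows that on $\frac14\Delta_j$ the function $H_{t,j}$ is holomorphic, $|H_{t,j}'-1|\le1/2$, and $|H_{t,j}-H_{t,j-1}|\le2\eta_j$. Cauchy's inequalities give \eqref{cauchy}. The rest follows by summing and passing to the limit.
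\end{proof}

\begin{rmk}\label{abel}
Suppose $f$ satisfies \eqref{nf} with factors $\chi_{q_i}$. By \eqref{fe}, $h=g\circ H_t$ satisfies $h\circ\exp_k=f\circ h$. Since $\log_mh-\log_mx\to0$ for large $m$, we have $L\circ h-L\to0$. Therefore $L(f^{\circ n}(h(x)))-kn\to L(x)$, and
$$A_f=\tfrac1kL\circ H_t^{-1}\circ g^{-1}$$
near $+\infty$. On the rest of its half-line, $A_f=A_f\circ f^{\circ m}-m$ for a fixed $m$.

If $B$ is any Abel function of $f$ in a Hardy field with $L$, then $B-A_f$ is $f$-invariant and continuous, so bounded. As $A_f-L/k\to0$, the germ $B-L/k$ is bounded and hence converges. So $B-A_f$ is constant.
\end{rmk}

\begin{rmk}\label{nearby}
Let $(t,x)\in U$ with $x$ infinite, and let $|z-x|\le4\eta(e^x)$. By (P2), $\theta(q_0,z)-\theta(q_0,x)$ is infinitesimal for each phase $\theta$. So the members of the chain at $(q_0,z)$ are subanalytic functions of $z$ and the members at $(q_0,x)$. The same holds for the partial derivatives of $\chi$ at $(q_0,z)$.
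\end{rmk}

\subsection{Showing \texorpdfstring{$H$}{H} is quasianalytic}

A \emph{weight} is a nondecreasing sequence $\mu(i)\ge1$ with $\mu(i)=O(i)$. Let $C_\mu$ be the Denjoy--Carleman class given by local bounds
$$|\partial^\alpha g|\le c^{|\alpha|+1}\,|\alpha|!\,\mu(1)\cdots\mu(|\alpha|).$$
It has the closure properties in (F4), and it is quasianalytic if $\sum1/(i\mu(i))=\infty$; see \cite{RSW}. Call $\mu$ \emph{$\delta$-good} if $\mu(i)\le\log i$ for all large $i$ such that $L(i)$ modulo $1$ avoids some fixed finite union of arcs of total length at most $\delta$. Call a smooth function \emph{lacunary} if, for each point and each $\delta>0$, it lies in $C_\mu$ near that point for some $\delta$-good $\mu$.

\begin{lemma}\label{lacunary}
The restrictions of lacunary functions to compact boxes generate a base structure, and $H$ is lacunary.
\end{lemma}

\begin{proof}
The maximum of two $\delta$-good weights is $2\delta$-good, so lacunary functions inherit the closure properties. If $\delta<1$, there are $0<\lambda_1<\lambda_2<1$ such that $\mu(i)\le\log i$ on $[E(n+\lambda_1),E(n+\lambda_2)]$ for all large $n$. The sum of $1/(i\log i)$ over this interval is $E(n-2+\lambda_2)-E(n-2+\lambda_1)+o(1)$, which tends to infinity. So (F4) applies.

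Fix $(t^0,x^0)\in U$ and a small $\delta>0$. Put $a=L(x^0)+d$ and
$$R_j=E(a+j-2+\delta),\qquad N_j=E(a+j-1-2\delta).$$
We have $L(y^c)-L(y)\to0$ for every $c>0$. So, for large $j$ and uniformly near $(t^0,x^0)$,
$$4/\rho_j\le R_j,\qquad 2\eta_j\le1/E(a+j-\delta)\le2^{-j}R_j^{-N_j}.$$
For these $j$ set $\mu(i)=R_j$ when $N_j<i\le N_{j+1}$, and set $\mu(i)=1$ for smaller $i$. Then $\mu(i)\le i$. Also $\mu(i)\le\log i$ for large $i$, unless $L(i)\in[a-2\delta,a+\delta]$ modulo $1$. So $\mu$ is $3\delta$-good. The right side of \eqref{cauchy} is at most
$$2^{-j}\alpha!\,R_j^{|\alpha|-N_j}\le2^{-j}\alpha!\,\mu(1)\cdots\mu(|\alpha|).$$
The finitely many earlier terms are analytic, so $H\in C_\mu$ near $(t^0,x^0)$.
\end{proof}

\subsection{Independence of the derivatives of \texorpdfstring{$H$}{H}}

Fix $K$ as in Section 3 and a finite set $S\subseteq P(K)$ closed under $s$. Let $\sigma$ be composition with $\exp$ on the right. Let $\FF_N\subseteq F$ be the model of $T_{\an}$ generated by the members of the chain at the points $(q,x_n)$, where $n<N$ and $q$ is a component of an element of $S$. Remark \ref{nearby}, the finite form of \eqref{fe}, and induction give
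$$\partial^\alpha H_{t,j}\in\FF_{j+1}\subseteq F_{d+j}\qquad(t\in S).$$

Let $\hat F$ be the Cauchy completion of the ordered field $F$. It is real closed, and restricted analytic functions extend to it by uniform continuity. So $\hat F\vDash T_{\an}$ by (F1). By continuity, $\sigma$ extends to an elementary embedding and $D=d/dx$ extends to a derivation.

By Lemma \ref{structure}(2) and density, an element of $\hat F$ bounded by an element of $F_n$ is congruent modulo $\mm_n$ to a unique element of $F_n$. Call this its \emph{truncation} $\pi_n$. A finitely generated submodel of $\hat F$ has a value group of finite rank, so it is bounded. For large $n$, the map $\pi_n$ is therefore defined on all of it. It preserves the ordered field structure and the restricted analytic functions, so it is an elementary embedding there.

By \eqref{cauchy}, the limits $\partial^\alpha H_t=\lim_j\partial^\alpha H_{t,j}$ exist in $\hat F$, and $\pi_{d+j}(\partial^\alpha H_t)=\partial^\alpha H_{t,j}$. By (P3), there is at most one parameter $t_*$ all of whose factors are the identity, and it is a real point. Call $\partial^\alpha H_t$ \emph{trivial} if $t=t_*$ and $\partial^\alpha$ is a power of $\partial_x$, possibly the zeroth.

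\begin{prop}\label{independent}
The nontrivial $\partial^\alpha H_t$, $t\in S$, are independent over $F$ for definable closure in $T_{\an}$.
\end{prop}

Let $\dd:\hat F\to\Omega$ be the universal derivation vanishing on $F$. Elements are independent over $F$ exactly when their differentials are linearly independent. We extend the operators to forms by
$$\sigma(a\,\dd y)=\sigma a\,\dd\sigma y,\qquad D(a\,\dd y)=a'\,\dd y+a\,\dd y',\qquad \dd(a\,\dd y)=\dd a\wedge\dd y.$$
These are well defined by the chain rule. Put $\Sigma=\sigma^k$ and $J=x_k'=x_1\cdots x_k$, so that $D\Sigma=J\Sigma D$. The proof of Proposition \ref{independent} needs three lemmas.

\begin{lemma}\label{difference}
The fixed field of $\Sigma$ is $K$. If $a\in\hat F$, $c\in\QQ$, $j\in\{1,2\}$, and
$$J^j\Sigma a-a=c\sum_{0\le i<k}(x_i')^j,$$
then $a=c=0$.
\end{lemma}

\begin{proof}
If $a\notin K$, then either $a$ or $1/(a-\pi_{-1}a)$ has a height, and $\Sigma$ raises heights by $k$. This proves the first claim.

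Suppose that $a\ne0$ solves the equation. If $a$ has positive height, the left side is too large. If $1/a$ has positive height, the left side is a nonzero infinitesimal, and the right side is not. So $a=\gamma x^\lambda(1+O(x^{-\epsilon}))$ with $\gamma\in K^\times$, $\lambda\in\QQ$, and rational $\epsilon>0$. If $\lambda>-j$, then $J^j\Sigma a$ has height $k$, which is again too large. Thus $\lambda\le-j$, and $J^j\Sigma a$ is congruent modulo $\mm_0$ to $0$ or $\gamma(x_{k-1}')^j$. Hence $a$ is congruent modulo $\mm_0$ to a $K$-linear combination of the $(x_i')^j$. Such a combination is zero or does not tend to $0$. This contradicts $a\sim\gamma x^\lambda$ with $\lambda<0$. So $a=0$, and then $c=0$.
\end{proof}

\begin{lemma}\label{noODE}
Let $\omega_1,\dots,\omega_r\in\Omega$ be linearly independent over $K$, with $\Sigma\omega_i=J\omega_i$. Then all the $D^n\omega_i$ are linearly independent over $\hat F$.
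\end{lemma}

\begin{proof}
We have $\Sigma D^n\omega_i=(J^{-1}D)^n(J\omega_i)=J^{1-n}\mathcal P_n\omega_i$. With $\Lambda=J'/J$, induction gives
$$\mathcal P_n=D^n+\tfrac12n(3-n)\Lambda D^{n-1}+\cdots,\qquad \mathcal P_3=D^3+(2\Lambda'-\Lambda^2)D+\cdots.$$
Here $\Lambda=\sum_{i<k}x_i'$. The chain rule for the Schwarzian derivative gives $2\Lambda'-\Lambda^2=-\sum_{i<k}(x_i')^2$.

Suppose there is a relation, and let $n$ be its least possible order. Among the relations between the $D^n\omega_i$ modulo lower derivatives, take a shortest one, with one coefficient equal to $1$. Applying $\Sigma$ shows that its coefficients are fixed by $\Sigma$, so they lie in $K$. Hence $n\ge1$. After a $K$-linear change of basis, $D^n\omega_1$ is a combination of lower derivatives.

Work modulo the span of the $D^m\omega_i$ with $m<n$ and $i\ne1$, which is stable under $\Sigma$. Write $D^n\omega_1\equiv\sum_{m<n}a_mD^m\omega_1$. Applying $\Sigma$ gives
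$$\mathcal P_n\omega_1\equiv\sum_{m<n}J^{n-m}(\Sigma a_m)\mathcal P_m\omega_1.$$
The coefficient of $D^{n-1}\omega_1$ yields $J\Sigma a_{n-1}-a_{n-1}=\frac12n(3-n)\Lambda$. By Lemma \ref{difference}, $n=3$ and $a_2=0$. The coefficient of $D\omega_1$ then yields $J^2\Sigma a_1-a_1=-\sum_{i<k}(x_i')^2$, contradicting the same lemma.
\end{proof}

\begin{lemma}\label{function}
Let $t\in S$ and $Y\in\hat F$, with $\dd Y=(Y'/H_t')\,\dd H_t$. Then there is $g\in\HH$ such that $\pi_{d+j}Y=g\circ H_{t,j}$ for all large $j$.
\end{lemma}

\begin{proof}
If $H_t\in F$, then $Y\in F$ and we take $g=Y\circ H_t^{-1}$. Otherwise $Y=\Phi(c,H_t)$, where $c$ is a tuple from $F$ and $\Phi(c,y)$ is subanalytic and analytic near $(c,H_t)$. The hypothesis says that $\Phi_y=Y'/H_t'$ there. Hence $\Phi_c(c,y)\cdot c'=0$ at $y=H_t$.

Since $H_t\notin F$, this identity holds on an interval $(\alpha_1,\alpha_2)$ around $H_t$, with $\alpha_i\in F$ and $|\alpha_i-x|\le1$. So $\Phi(c(x),y)$ has zero $x$-derivative on the band $\alpha_1(x)<y<\alpha_2(x)$, for large $x\in K$. The $\alpha_i$ are eventually increasing, so the horizontal sections of the band are intervals. Thus $\Phi(c(x),y)=g(y)$ there. Now apply $\pi_{d+j}$.
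\end{proof}

\begin{proof}[Proof of Proposition \ref{independent}]
Fix $n\ge1$. Let $\mathbf A=\prod_{t\in S}K[\tau]/(\tau)^{n+1}$, where in each factor $\tau$ is a tuple of local coordinates at $t$. Let $\mathbf H=(\mathbf H_t)\in\mathbf A\otimes_K\hat F$ consist of the Taylor polynomials of $H$ in the parameter. Put
$$\omega=\dd\mathbf H/\mathbf H'\in\mathbf A\otimes_K\Omega.$$

Let $W(t,y)=\chi_{q_0}(\log y)$. By Remark \ref{nearby}, for $|y-e^x|<4\eta(e^x)$ its partial derivatives are subanalytic functions of $y$ with parameters in $F$. So \eqref{fe} holds in $\hat F$ by continuity, in the form $\mathbf H_t=W(t+\tau,\sigma\mathbf H_{st})$. Here the right side is expanded by Taylor's formula, and the coordinates at $st$ are those at $t$, permuted cyclically. It follows that
$$\dd\mathbf H_t=W_y\,\sigma\,\dd\mathbf H_{st},\qquad \mathbf H_t'=W_y\,e^x\,\sigma\mathbf H_{st}'.$$
Dividing and iterating $k$ times gives $\Sigma\omega=J\omega$. A direct computation also gives
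\begin{equation}\label{MC}
\dd\omega=\frac{\dd\mathbf H\wedge\dd\mathbf H'}{(\mathbf H')^2}=\omega\wedge D\omega.
\end{equation}

Write $\omega=\sum a_i\otimes\omega_i$, with the $a_i$ and the $\omega_i$ each linearly independent over $K$. Let $\mathbf B\subseteq\mathbf A$ be the span of the $a_i$. Lemma \ref{noODE} applies to the $\omega_i$, so the forms $\omega_i\wedge D\omega_j$ are linearly independent. Then \eqref{MC} shows that $a_ia_j\in\mathbf B$. Thus $\mathbf B$ is closed under multiplication.

Suppose all elements of $\mathbf B$ have equal constant terms at $t$ and $t'$. Then $\dd H_{t'}/H_{t'}'=\dd H_t/H_t'$, and Lemma \ref{function} gives $H_{t',j}=g\circ H_{t,j}$ for all large $j$. Comparing consecutive $j$, we see that $t$ and $t'$ have the same $\psi_j$ for large $j$. So $t=t'$ by (P3).

Suppose next that the derivative $\partial_v$ at $t$ annihilates $\mathbf B$. Then Lemma \ref{function} applies to $Y=\partial_vH_t$, and $\partial_vH_{t,j}=g\circ H_{t,j}$ for large $j$. Differentiating $H_{t,j}=H_{t,j-1}\circ\psi_j$ gives $\partial_v\psi_j=0$ for large $j$. So $v=0$ by (P3).

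The algebra $K+\mathbf B$ therefore separates the points of $S$ and maps onto each cotangent space. The first property puts the idempotents of $\mathbf A$ in it, and the second then gives $K+\mathbf B=\mathbf A$. So $\mathbf B$ is either $\mathbf A$ or the maximal ideal of a point $t$. In the latter case $\dd H_t=0$. Then $H_t\in F$, its truncations stabilize, and $t=t_*$. Conversely $\dd H_{t_*}=0$.

Consequently there are exactly $(n+1)\dim_K\mathbf B$ nontrivial derivatives of order at most $n$ in the parameter and at most $n$ in $x$. Their differentials span a space containing the $D^m\omega_i$ with $m\le n$. By Lemma \ref{noODE}, these are $(n+1)\dim_K\mathbf B$ independent forms. So the differentials are independent.
\end{proof}

\subsection{Magnitudes generated by the derivatives of \texorpdfstring{$H$}{H}}

Let $M_N\subseteq F/\OO$ be the $\QQ$-span of the phases $\theta(q,x_n)$ used in $\FF_N$, and let $M=\bigcup_NM_N$. Let $\RR M$ be its real span, and let $M^K$ be the part of $\RR M$ represented by elements of $K$.

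\begin{lemma}\label{module}
\begin{enumerate}
\item $M^K$ has finite real dimension. There are finitely many $\xi_i\in\RR M$, each having a height, such that the $\xi_i(x_n)$ have distinct magnitudes and form a basis of $\RR M$ modulo $M^K$.
\item For large $N$, if $\zeta\in M$ and $\sigma^n\zeta\in M_{n+N}$ for some $n$, then $\zeta\in M_N$. In particular $M\cap M^K\subseteq M_N$.
\item Let $y$ list $r$ distinct nontrivial derivatives $\partial^\alpha H_t$, $t\in S$, and put $y_j=\pi_{d+j}y$. For large $N$, and then large $j$, the tuple $y_j$ is independent over $\FF_N$, and $\Gamma\langle\FF_N,y_j\rangle$ contains $r$ elements of $M$ that are linearly independent modulo $M_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $\RR M$ over $\RR[\sigma]$ is finitely generated. Hence so is its submodule $M^K$, on which $\sigma$ is the identity. Every other element has a height. The map $\sigma$ acts injectively on the magnitudes of these elements and raises heights by one. Elements whose magnitudes lie in different orbits are independent over $\RR[\sigma]$, so there are finitely many orbits. Choose $\xi_i$ of least height in each. Only finitely many magnitudes have a given height, so subtracting leading terms shows that the $\xi_i(x_n)$ span.

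(2) The maps $M_N/M_{N-1}\to M_{N+1}/M_N$ induced by $\sigma$ are surjections between spaces of finite dimension. So they are bijective for large $N$, which gives the first claim. If $\zeta\in M\cap M^K$, then $\sigma^n\zeta=\zeta\in M_{n+N}$ for large $n$.

(3) We claim that $\Gamma\langle K,\FF_N\rangle=K+\QQ\log x+M_N$. Starting from $F_0$, adjoin the exponentials $e^\theta$ in order. Suppose $\theta$ lies in the span of $K$, $\log x$, and the earlier phases. The coefficient of $\log x$ is zero, because no element of $F$ has the magnitude of $\log x$. So $e^\theta$ is already in the field. Otherwise $\Gamma$ grows by exactly $\QQ\theta$, by (F2). This proves the claim. With (2), it gives $\Gamma(\FF_N)\cap M=M_N$ for large $N$.

Let $N'\ge N$. A phase in the span of the earlier phases adds nothing to the field, so $\dim(\FF_{N'}/\FF_N)\le\dim_\QQ M_{N'}/M_N$. Therefore equality holds in (F2) for $\FF_{N'}/\FF_N$, and $\Gamma(\FF_{N'})=\Gamma(\FF_N)+M_{N'}$. Both sides of (F2) are additive in towers, so equality also holds for each intermediate model over $\FF_N$. For large $j$, truncation preserves the type of $y$ over $\FF_N$. By Proposition \ref{independent}, $\langle\FF_N,y_j\rangle$ is then an intermediate model of dimension $r$ over $\FF_N$.
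\end{proof}

We now evaluate at points of $\MM$. Let $u\in\MM$ be positive infinite and put $u_n=\exp_nu$. An element is \emph{negligible} for $u$ if its absolute value is less than every $1/u_n$. By \cite[\S2]{DL}, there is a submodel $K\ni u$ for $T_{\an,\exp}$ in which the $u_n$ are cofinal, such that every element bounded by some $u_n$ differs negligibly from an element of $K$, its \emph{residue}. We apply the preceding results to this $K$.

\begin{lemma}\label{Hcount}
After $u$ is replaced by any sufficiently high iterate $u_n$, the following hold.
\begin{enumerate}
\item The $\xi_i(u_n)$ have distinct magnitudes, exceeding those of $M^K$. There is an injective linear map $\ev:\RR M\to\MM/\OO$ which fixes $M^K$ and sends $\xi_i(x_n)$ to $\xi_i(u_n)$ and $\theta(q,x_n)$ to $\theta(q,u_n)$.
\item Fix $r$ distinct nontrivial derivatives $\partial^\alpha H_t$, $t\in S$. Take $N$ large, and then $n$ large. Suppose a model $F'\subseteq\MM$ of $T_{\an}$ contains, up to negligible errors, the $r$ numbers $\partial^\alpha H(t,u_n)$ and the generators of $\FF_N$ evaluated at $u_n$. Then $\Gamma(F')$ contains $r$ elements of $\ev(M)$ that are linearly independent over $\QQ$ modulo $\ev(M_{n+N})$.
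\end{enumerate}
\end{lemma}

\begin{proof}
(1) Heights separate $\xi_i(u_n)$ from $\xi_{i'}(u_{n'})$ when $|n-n'|$ is large. The other comparisons involve finitely many quotients of germs. Each has an infinitesimal limit in $K$, and is within $1/u$ of it at all large arguments. This proves the first sentence, so the prescription on $M^K$ and the $\xi_i(x_n)$ defines an injective map. The expansions of the finitely many $\theta(q,x)$ in our basis hold with finite error at all large arguments. This gives the formula for the phases.

(2) Take $y_j$ and $\zeta_1,\dots,\zeta_r\in M$ from Lemma \ref{module}(3). Choose a basis $c$ of $\FF_N$ among its generators. There are subanalytic $\Phi_i$ with $\Phi_i(c,y_j)\asymp e^{\zeta_i}$. They are continuous at the independent tuple $(c,y_j)$. So for some positive $\epsilon\in F_{d+j}$, they vary by a factor of at most $2$ within distance $\epsilon$ of this tuple. These statements remain true on setting $x=u_n$, for large $n$.

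By \eqref{cauchy}, the numbers $\partial^\alpha H(t,u_n)$ are within $\epsilon(u_n)/2$ of $y_j(u_n)$ for large $n$. Negligible errors are smaller than $\epsilon(u_n)/2$. Hence $\Gamma(F')$ contains $\zeta_i(u_n)=\ev(\sigma^n\zeta_i)$. Their independence follows from Lemma \ref{module}(2).
\end{proof}

\section{An o-minimal structure defining \texorpdfstring{$E$ and $H$}{E and H}}

Let $\mathcal R$ be any base structure, $E$ any smooth solution as in Section 2, and $H$ as in Section 4.

\begin{defn}
A smooth function $g:\RR^n\to\RR$ is \emph{admissible} if each $p\in\MM^n$ lies in the extension of a real open set on which $g$ is a composition of smooth $\mathcal R$-definable functions, $\exp$, $\log$, $E$, and $H$. We require that, at $p$, every argument of $E$ and every last argument of $H$ in this expression be positive infinite.
\end{defn}

\begin{theorem}\label{criterion}
The expansion of the real field by all admissible functions is o-minimal.
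\end{theorem}

The main step is to bound, uniformly in $b\in\RR^l$, the number of nondegenerate critical points of $z\mapsto g(b,z)$ for an admissible $g$. Suppose there is no bound. By compactness and Ramsey's theorem, there are $b\in\MM^l$ and a nonconstant sequence $(z_i)_{i\in\QQ}$ of such critical points which is indiscernible over $b$ in $\MM$. One expression for $g$ then works at every $(b,z_i)$. We will reach a contradiction in the next two subsections.

\subsection{Counting magnitudes}

Let $X_i$ list the following elements, among which we single out certain \emph{phases}.
\begin{enumerate}
\item[(a)] The coordinates of $b,z_i$ and all intermediate values in the expression for $g(b,z_i)$. The phases are the arguments of $\exp$ and the values of $\log$.
\item[(b)] For each argument $a$ of $E$ in that expression and each $j\in\NN$, the numbers $E(a-j)$, $E'(a-j)$, and $\log E'(a-j)$. The last of these are the phases.
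\item[(c)] For each argument $(t,u)$ of $H$ in that expression and each $n\in\NN$:
\begin{itemize}
\item the values of $H$ and its first partial derivatives at $(s^nt,u_n)$;
\item the members of the chain at $(q_n,\log H(s^{n+1}t,u_{n+1}))$;
\item the members of the chain at $(q,u_n)$, for every component $q$ of $t$.
\end{itemize}
The phases are those of the chain at the points $(q,u_n)$.
\end{enumerate}
Fix a finite $I\subseteq\QQ$. Let $X_I$ be the union of the $X_i$ with $i\in I$, and let $V\subseteq\Gamma\langle X_I\rangle$ be the $\QQ$-span of its phases modulo $\OO$.

We sort the arguments of $E$ into \emph{clusters} $c$ according to $\approx$. By subtracting natural numbers from the members of a cluster, we obtain distinct \emph{base points} $a^1,\dots,a^\nu$, infinitely close to each other. By Lemma \ref{close}, we may assume that $\log E'(a^i-j)$ modulo $\OO$ is independent of $i$, for all $j\in\NN$. Let $V^c$ be the $\QQ$-span of these classes. Their magnitudes, those of the $E(a^1-j-1)$, are the \emph{scales} of $c$.

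Two arguments $(t,u),(t',u')$ of $H$ lie in the same cluster if some $u_n-u'_{n'}$ is negligible for $u$. By repeatedly applying $(t,u)\mapsto(st,e^u)$ to the members of a cluster, we obtain base points $(t^i,u^i)$ with each $u^i$ negligibly close to $u=u^1$. Choose $K$ for $u$ as above. Since $\beta$ is proper and $\beta(t^i)<u^i$, each $t^i$ has a residue in $P(K)$. Let $S$ consist of these residues and their cyclic shifts. Moving the base points further if necessary, put $V^c=\ev(M)$ as in Lemma \ref{Hcount}. The scales of $c$ are the magnitudes of the $\xi_i(u_n)$. By continuity, passing to residues changes the members of the chain only negligibly. So $V^c$ is the span of the phases from the base points onward.

\begin{lemma}\label{scales}
Two distinct clusters share only finitely many scales.
\end{lemma}

\begin{proof}
Two $E$-clusters share none, by the definition of $\approx$. The scales of an $E$-cluster form a decreasing sequence, while those of an $H$-cluster are well ordered. This settles the mixed case.

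Suppose two $H$-clusters share infinitely many scales. By \eqref{loglevel}, $u_m-u'_{m'}$ is infinitesimal for pairs $(m,m')$ with both entries arbitrarily large. Taking logarithms shows that $m-m'$ is the same for all these pairs. It also shows that the difference for one fixed pair is at most $1/u_m$ for arbitrarily large $m$. That difference is negligible, so the clusters coincide.
\end{proof}

Move the base points so far that different clusters have no common scale, and no scale is a magnitude of the sum of the spaces $M^K$. Let $V^0$ be the span of the finitely many phases that occur in (a) or precede the base points. The sum map
\begin{equation}\label{sum}
V^0\oplus\bigoplus_cV^c\longrightarrow V
\end{equation}
is onto. Its kernel has finite dimension. Indeed, a relation among the $V^c$ alone involves only the spaces $M\cap M^K$, which have finite dimension over $\QQ$ by Lemma \ref{module}(2).

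\begin{lemma}\label{key}
We have $\dim_\QQ\Gamma\langle X_I\rangle/V\le l$.
\end{lemma}

\begin{proof}
Let $Z\subseteq\Gamma\langle X_I\rangle$ have finite dimension, with $Z\cap V=0$. We cut the lists off at a late stage. Each cluster will supply $r_c$ \emph{terminal values} and $r_c$ new magnitudes.

For an $E$-cluster, stop (b) at the points $a^i-m$, with $m$ large. The terminal values are those of $E$ and $E'$ at these points, so $r_c=2\nu$. Let $V'^c$ be the span of the $\log E'(a^1-j)$ with $j\le m$.

For an $H$-cluster, take $N$ large and then a large multiple $n$ of $k$. Keep the values of $H$ and its first derivatives as far as the points $(t^i,u^i_n)$. Keep the chains from the second item of (c) that link these values through \eqref{fe}. Keep the chains from the third item as far as $u^i_{n+N-1}$, and let $V'^c=\ev(M_{n+N})$.

Group the points $(t^i,u_n^i)$ by the residue $\bar t$ of $t^i$. Complete each group to a rectangular grid. If $\bar t=t_*$, also use the coordinates of $t_*$ as nodes. Let $e_\nu$ be the number of nodes in coordinate $\nu$; it does not depend on $n$ or $N$. Adjoin the values of $\partial^\alpha H$ on the grid for all $\alpha$ with entries $0$ or $1$. There are $\prod_\nu2e_\nu$ of them.

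Take divided differences in each variable, with all nodes doubled. For each $\alpha$ with $\alpha_\nu<2e_\nu$, we obtain the value of $\partial^\alpha H/\alpha!$ at some point of the box spanned by the grid. By Lemma \ref{converge}, it differs negligibly from $\partial^\alpha H(\bar t,u_n)/\alpha!$. These derivatives also number $\prod_\nu2e_\nu$. If $\bar t=t_*$, the two lists have equally many trivial entries, namely twice the number of nodes in the last coordinate. The terminal values of the cluster are the nontrivial grid values, and $r_c$ is their total number.

Let $X'$ be the finite set consisting of (a) and everything kept or adjoined. The phases in $X'$ span $V'=V^0+\sum_cV'^c$. Put $r=\sum_cr_c$. At a sufficiently late stage, $Z\subseteq\Gamma\langle X'\rangle$ and the kernel of \eqref{sum} lies in $V^0\oplus\bigoplus V'^c$. Then $V/V'=\bigoplus V^c/V'^c$. By Lemmas \ref{Ecount} and \ref{Hcount}, $\Gamma\langle X'\rangle$ contains $r$ elements of $V$ that are independent modulo $V'$. So (F2) gives
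\begin{equation}\label{lower}
\dim\langle X'\rangle\ge\dim_\QQ Z+\dim_\QQ V'+r.
\end{equation}

For the opposite bound, impose the following $l+\dim_\QQ V'+r$ linear conditions on a derivation $\partial:\langle X'\rangle\to\MM$:
\begin{itemize}
\item $\partial b=0$;
\item $\partial$ respects $\exp$ at phases forming a basis of $V'$;
\item for each terminal value, $\partial$ respects the function concerned at the point concerned.
\end{itemize}
Rational powers and restricted $\exp$ are definable in $\mathcal R$. So $\partial$ respects $\exp$ at every element of $\langle X'\rangle$ whose class lies in $V'$. The trivial grid values are respected automatically.

Since $E(a)=\log E'(a+1)-\log E'(a)$, the identities $E(a+1)=\exp E(a)$ and $E'(a+1)=E(a+1)E'(a)$ show that $\partial$ respects $E$ and $E'$ all the way back to the original arguments. Likewise, \eqref{fe} and Remark \ref{nearby} show that $\partial$ respects $H$ and its first derivatives back to the original arguments.

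Thus every element of $X'$ is the value at $(b,(z_i)_{i\in I})$ of a smooth function that $\partial$ respects there. Also $\partial$ respects $\nabla_zg$ at each $(b,z_i)$. As $\nabla_zg(b,z_i)=0$ and the Hessian is invertible, $\partial z_i=0$. So $\partial=0$, and $\dim\langle X'\rangle\le l+\dim_\QQ V'+r$. Comparing with \eqref{lower} gives $\dim_\QQ Z\le l$.
\end{proof}

\subsection{Bounding the number of critical points}

By a \emph{phase combination} $w=(w_i)$ we mean a fixed rational linear combination of phases, evaluated in each $X_i$.

\begin{lemma}\label{descent}
Let $y_i$ be a fixed $\mathcal R$-definable function of $X_i$, and suppose $(y_i)$ is nonconstant. There are a phase combination $w$ and $i\in\{-1,1\}$ such that $w_0-w_1$ is infinite and
$$|w_0-w_1|=\log|y_0-y_1|-\log|y_i-y_{i+1}|+O(1).$$
\end{lemma}

\begin{proof}
The sequence $(y_i)$ is strictly monotone. The standard part in $[0,\infty]$ of $(y_j-y_i)/(y_h-y_j)$ is the same for all $i<j<h$. If it were finite and nonzero, we would have $y_3-y_1\sim y_2-y_1$. Then $y_3-y_2\prec y_2-y_1$, which is a contradiction. Reversing the order if necessary, assume the standard part is $\infty$.

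Then $\gamma_i=\log|y_i-y_h|+\OO$ is independent of $h>i$, and $\gamma_0\ne\gamma_1$. Apply Lemma \ref{key} with $I=\{0,\dots,l+1\}$. We get a relation
$$\sum_{i=0}^l\lambda_i\gamma_i=\sum_{j\in I}w^{(j)}_j+\OO,$$
where the $w^{(j)}$ are phase combinations and some $\lambda_{i_0}$ is $1$. By indiscernibility, the relation persists when the index $i_0$ is replaced by $i_0+\frac12$. Subtract the two relations and use indiscernibility again. This gives $\gamma_0-\gamma_1=w_0-w_1+\OO$ for $w=w^{(i_0)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Call an argument $a=(a_i)$ of $E$ \emph{moving} if $a_0\not\approx a_1$. We first find a phase combination $w$ with
\begin{equation}\label{slow}
1\prec w_0-w_1\prec E(\max(a_0,a_1)-m)\quad\text{for all moving $a$ and all $m\in\NN$.}
\end{equation}
If no argument is moving, apply Lemma \ref{descent} to a nonconstant coordinate of $z$. Otherwise apply it to the moving argument $a$ for which $a^*=\max(a_0,a_1)$ is least. For $i=\pm1$, one of $a_i,a_{i+1}$ is at most $a^*$. So Lemma \ref{close}(1) gives $1/|a_i-a_{i+1}|<E(a^*-m)$ for all $m$. Also $|a_0-a_1|\le a^*$, and \eqref{slow} follows.

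Now apply Lemma \ref{descent} to $w$, then to the resulting combination, and so on. Each new difference is infinite and at most the logarithm of the previous one. We obtain infinitely many differences $w_0-w_1$ satisfying \eqref{slow}, with strictly decreasing magnitudes.

To see that this is impossible, form the clusters for $I=\{0,1\}$. If $a$ is not moving, then $a_0-a_1$ is infinitely close to an integer. The differences $a_1-a_2$ and $a_0-a_2$ are close to the same integer, so it is $0$. Hence
$$\log E'(a_0-j)-\log E'(a_1-j)$$
is finite for large $j$. Among the moving arguments, keep one for each $\approx$-class of $a_0$. The others give the same differences modulo $\OO$ for large $j$, up to a shift of $j$. The elements $a_0,a_1$ of the kept arguments are pairwise inequivalent. Indeed, $a_0\approx a'_1$ would imply $a_{-1}\approx a_1'\approx a_0$.

Thus, modulo $\OO$ and a space of finite dimension, every $w_0-w_1$ is a real combination of:
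\begin{itemize}
\item the displayed differences, for kept $a$ and large $j$;
\item the elements $\xi_i(u_n)$ of the $H$-clusters.
\end{itemize}
These elements have pairwise distinct magnitudes, and adding a space of finite dimension creates only finitely many more. The magnitudes of the first kind are those of $E(\max(a_0,a_1)-j-1)$, which \eqref{slow} excludes. The remaining magnitudes form a well ordered set. This is the desired contradiction, so the number of nondegenerate critical points is uniformly bounded.

It remains to verify (F5). Admissible functions are closed under composition. A quantifier-free set intersected with a variable affine subspace is a projection of a set $\{z:h(b,z)=0\}$, with $h$ admissible. Suppose this zero set has at least $N$ components. Split it into $N$ disjoint nonempty closed sets, choose a point in each, and take $R$ larger than $|z|^2+|z|$ at these points. For large $\lambda$ and all $|v|\le1$, the set where
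$$\lambda h(b,z)^2+|z|^2-v\cdot z\le R$$
lies in a fixed ball and close to the zero set. It therefore splits into $N$ disjoint compact pieces, each containing a local minimum of the left side. By Sard's theorem we can choose $v$ so that these minima are nondegenerate. Treating $(b,\lambda,v)$ as parameters, we conclude that $N$ is bounded.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{main} and \ref{families}]
Let $E=L^{-1}$, and let $\mathcal R$ be the base structure of Lemma \ref{lacunary}. Given $\chi$ and $k$, consider $\exp$, the restricted analytic functions precomposed in each variable with $z/\sqrt{1+z^2}$, and
$$E(z^2),\qquad H\big(\kappa(v),\beta(\kappa(v))+1+z^2\big).$$
Here $\kappa$ ranges over the explicit parametrizations of the components of $P$. All these functions are admissible. For the last two, the displayed expression works when the last argument is infinite. Otherwise the variables are finite, because $\beta\circ\kappa$ is proper, and the function is $\mathcal R$-definable near their standard part. By Theorem \ref{criterion}, the structure
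$$\mathcal S(\chi,k)=\big(\RR_{\an,\exp},\ E|_{[0,\infty)},\ H|_{\{x\ge\beta(t)+1\}}\big)$$
is o-minimal.

If $\tilde\chi$ extends $\chi^{[j]}$ and $k$ divides $\tilde k$, then $\mathcal S(\chi,k)$ is a reduct of $\mathcal S(\tilde\chi,\tilde k)$. Indeed, repeating the tuple $t$ does not change $H_t$, and the function attached to $\chi^{[j]}$ is $H_t^{[j]}$. The new threshold is at most a constant multiple of the old one. So a fixed number of applications of \eqref{fe} makes up for the change of domain.

Start with the family of Example \ref{tetration}, and apply Proposition \ref{extend} to the given families in turn. At each step, replace $k$ by a multiple divisible by all levels that occur. This gives an increasing sequence of o-minimal structures. By Remark \ref{abel}, they define the functions in Theorem \ref{families}(1). At any stage, one more application of Proposition \ref{extend} also accommodates any finite set of individual germs $f$. A formula involves only finitely many functions, so the expansion by all these functions together is o-minimal. This proves Theorem \ref{main} and Theorem \ref{families}(1).

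For Theorem \ref{families}(2), put $c=\log\log b$. The affine map $\lambda_b(x)=x\log b+c$ conjugates $e_b(x)=b^x$ to $e^x+c$. By Example \ref{tetration} and Remark \ref{abel},
$$B_b=L\circ H_c^{-1}\circ\phi_c^{-1}\circ\lambda_b$$
is an Abel function of $e_b$, smooth in $(b,x)$ on a set $\{\lambda_b(x)>c^2+\mathrm{const}\}$. We have $\lambda_b(1)=e^c+c$ and $e^x+c\ge x+1+c$. For $b\ge b_0$, the number $1+c$ has a positive lower bound. So there is $m$, independent of $b\ge b_0$, such that $e_b^{\circ m}(1)$ lies in this set. Define $T$ by
$$B_b\big(e_b^{\circ m}(T(b,y))\big)=B_b\big(e_b^{\circ m}(1)\big)+y.$$
Since $B_b'>0$ and $B_e=L$, this function has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{szekeres}]
The function $A_*$ is analytic on $(0,\infty)$, has positive derivative, and satisfies $x^2A_*'(x)\to2$ as $x\to0^+$; see \cite{Sz} and \cite[Example 1.6]{CKP}. Near $0^+$, the map $e^x-1$ has the Fatou coordinate
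$$\Psi(x)=-\frac2x+\frac13\log x+\gamma(x),$$
where $\gamma$ is the Borel sum of a real series that is $1$-summable in the positive direction \cite{DuS}. We can write $A_*=\Psi+p\circ\Psi$ with $p$ periodic. Since $A_*'/\Psi'\to1$, the function $p$ is constant.

Let $\mathcal R$ be the structure $\RR_{\mathcal G}$ of \cite{DS}. It is a base structure, and it defines the sums of real series multisummable in the positive direction. In particular it defines $\gamma$ on some interval $(0,\epsilon)$.

Take $H$ from Example \ref{tetration}, and put $h=\phi_{-1}\circ H_{-1}$. Then $E=h^{-1}\circ A_*^{-1}$ is a smooth solution of $E(a+1)=\exp E(a)$ on a half-line, with $E'>0$. Apply Theorem \ref{criterion} with this $E$. The function $A_*^{-1}(z^2)$ is admissible: it is restricted analytic near finite points, and equals $h(E(z^2))$ at infinite ones. So are $\gamma(\epsilon/(2+z^2))$, $\exp$, and the total versions of the restricted analytic functions used above. Together these define $A_*$ near $+\infty$, near $0$, and on the compact interval in between.
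\end{proof}

\end{document}
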